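\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Sing}{\mathbf{Sing}}

\begin{document}

\title{Dimension of singular points on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal lower bound for the Hausdorff dimension of the set of singular vectors on a submanifold of $\RR^n$. Let $M$ be a $C^2$ submanifold of dimension at least $2$, or a $C^2$ curve in the plane. Then
$$\dim (M\cap\Sing_n)\ge \dim M-\frac{n}{n+1},$$
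with equality for almost every translate of $M$. Requiring the uniform exponent to exceed Dirichlet's value by $\eta$ costs at most $O(\sqrt\eta)$ in this bound. In particular, the real numbers $\xi$ for which $(\xi,\xi^2)$ is very singular form a set of dimension at least $1/3$. The proof is a relay of overlapping cusp excursions, resembling the one used by Guan and Wu \cite{GW} on product spaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dimension of singular vectors}
Let $n\ge2$. For $\xi\in\RR^n$ and $T\ge1$, set
$$\psi_\xi(T)=\min\{|p_0+p\cdot\xi|:(p_0,p)\in\ZZ\times\ZZ^n,\ 0<|p|\le T\},$$
where $|\cdot|$ is the Euclidean norm. By Dirichlet's theorem, $T^n\psi_\xi(T)$ is bounded. The vector $\xi$ is \emph{singular} if this quantity tends to $0$. It is \emph{very singular} if its uniform exponent
$$\hat\omega(\xi)=\liminf_{T\to\infty}\frac{-\log\psi_\xi(T)}{\log T}$$
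exceeds $n$. We write $\Sing_n$ for the set of singular vectors and $\Sing_n(\eta)=\{\xi:\hat\omega(\xi)\ge n+\eta\}$. Points of rational affine hyperplanes are singular for a trivial reason. The points lying on no such hyperplane are called \emph{totally irrational}.

The Hausdorff dimension of $\Sing_n$ was found by Cheung \cite{Ch} for $n=2$ and by Cheung and Chevallier \cite{CC} in general. The second assertion below is due to Das, Fishman, Simmons and Urba\'nski \cite{DFSU}.

\begin{theorem}\label{T:known}
One has $\dim\Sing_n=n-\frac n{n+1}$. Moreover, there is $c=c(n)>0$ such that $\dim\Sing_n(\eta)\le n-\frac n{n+1}-c\sqrt\eta$ for all small $\eta>0$.
\end{theorem}

\subsection{Singular points on manifolds}
Much less is known when $\xi$ is confined to a $k$-dimensional submanifold $M$. Singular points have measure zero on the parabola by Davenport and Schmidt \cite{DS}, and on every nondegenerate manifold by Kleinbock and Weiss \cite{KW}. For affine subspaces, Shah and Yang \cite{SY} gave upper bounds for their dimension.

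In the other direction, the known results are existence theorems. Kleinbock, Moshchevitin and Weiss \cite{KMW} found uncountably many totally irrational very singular points on every connected analytic $M$ with $k\ge2$ that lies in no rational hyperplane. By slicing, this gives dimension at least $k-2$, whereas the trivially singular points already have dimension $k-1$. Among plane curves, such points were constructed on the parabola and other rational conics by Roy \cite{R1,R2} (see also \cite{BL}), and recently on the curve $(\xi,\xi^3)$ by Moshchevitin \cite{Mo}.

Theorem \ref{T:known} suggests that the singular points of $M$ should have codimension at most $\frac n{n+1}$ in $M$. We prove this.

\begin{theorem}\label{T:main}
For each $n\ge2$ there are $C,\eta_0>0$ such that for every $C^2$ submanifold $M\subset\RR^n$ of dimension $k\ge2$ and every $\eta\in(0,\eta_0)$,
$$\dim\big(M\cap\Sing_n(\eta)\big)\ge k-\frac n{n+1}-C\sqrt\eta .$$
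\end{theorem}

\begin{theorem}\label{T:curve}
There are $C,\eta_0>0$ such that for every $C^2$ curve $\Gamma\subset\RR^2$ and every $\eta\in(0,\eta_0)$,
$$\dim\big(\Gamma\cap\Sing_2(\eta)\big)\ge\frac13-C\sqrt\eta .$$
\end{theorem}

Neither the main term nor the order of the error term can be improved.

\begin{corollary}\label{C:exact}
Let $M\subset\RR^n$ be a $C^2$ submanifold of dimension $k\ge1$, and assume that $k\ge2$ or $n=2$. Then $\dim(M\cap\Sing_n)\ge k-\frac n{n+1}$, and for almost every $a\in\RR^n$,
$$\dim\big((M+a)\cap\Sing_n\big)=k-\frac n{n+1}.$$
For each small $\eta>0$ and almost every $a$, one also has $\dim((M+a)\cap\Sing_n(\eta))\le k-\frac n{n+1}-c\sqrt\eta$.
\end{corollary}

The restriction on $k$ cannot be dropped.

\begin{proposition}\label{P:line}
For every odd $n\ge3$ there is a line in $\RR^n$ that contains only countably many singular points.
\end{proposition}

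We record some features of these results.
\begin{enumerate}
\item No curvature, analyticity or Diophantine condition is imposed on $M$.
\item The main term is $k-1+\frac1{n+1}$. So if $M$ is connected, analytic and in no rational hyperplane, the totally irrational singular points of $M$ have strictly larger dimension than the trivially singular ones.
\item The transcendental $\xi$ with $\hat\omega(\xi,\xi^2)>2$ form a set of dimension at least $1/3$. We know of no earlier proof that this dimension is positive.
\item Theorem \ref{T:known} is used only for the upper bounds in Corollary \ref{C:exact}.
\end{enumerate}

\subsection{Relays of cusp excursions}
By Dani's correspondence \cite{Da}, $\xi$ is singular exactly when an associated trajectory of lattices diverges. Guan and Wu \cite{GW}, following \cite{AGMS}, build divergent trajectories on a product of spaces of lattices as a relay. The factor in which escape is cheapest stays in the cusp almost all the time. Each of its returns is bridged by an excursion of another factor. The two overlap by a margin proportional to the elapsed time, and the dimension lost is governed by the fraction of time spent on bridges.

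Our construction resembles this scheme, with the factors replaced by tangent directions of $M$. One direction is spent on keeping an integer linear form $P$ small. Shortly before the excursion of $P$ ends, a second direction is spent on reaching a common zero of $P$ and a new form $Q$. Passing through such common zeros is Khintchine's device \cite{Kh}, also used in \cite{KMW}. Positive dimension comes from continuing along all the forms $Q-bP$.

The variational principle of \cite{DFSU}, which realizes the relay in \cite{GW}, does not apply on $M$. The directions normal to $M$ are beyond our control and may make the lattice very degenerate. We make no attempt to avoid this. Instead we time the relay by the \emph{last} successive minimum, and then degeneracy never lowers the count.

On a curve there is no second direction. In the plane we replace it by using rational lines that cross the curve at a small angle.

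\subsection{Some further questions}
We do not determine the dimension on a prescribed manifold. It can exceed our bound, for instance when $M$ lies in a rational hyperplane.

\begin{problem}
Does $\dim(M\cap\Sing_n)=\dim M-\frac n{n+1}$ hold for every nondegenerate analytic submanifold $M\subset\RR^n$?
\end{problem}

Our theorems give the inequality $\ge$, except for curves in $\RR^n$ with $n\ge3$.

\subsection{Organization of the paper}
Section \ref{S:red} reduces Theorem \ref{T:main} to surfaces and proves Corollary \ref{C:exact} and Proposition \ref{P:line}. Surfaces are treated in Section \ref{S:surf} and plane curves in Section \ref{S:curve}. These two sections are independent.

\section{Reduction to surfaces, and optimality}\label{S:red}

We use the following consequence of Eilenberg's inequality \cite[Theorem 7.7]{Ma}. If $X\subset\RR^N$ and $F:X\to\RR^m$ is Lipschitz, then
\begin{equation}\label{E:eil}
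\dim F^{-1}(y)\le\max\{\dim X-m,0\}\quad\text{for almost every }y\in\RR^m.
\end{equation}

After permuting coordinates, $M$ contains the graph of a $C^2$ map over a cube in $\RR^k$. Fixing the last $k-2$ parameters slices this graph into surfaces. By \eqref{E:eil}, if a set meets each slice in dimension at least $\alpha>0$, then it has dimension at least $\alpha+k-2$. So it suffices to prove Theorem \ref{T:main} for $k=2$.

\begin{proof}[Proof of Corollary \ref{C:exact}]
The lower bound follows from Theorems \ref{T:main} and \ref{T:curve} as $\eta\to0$. For the upper bounds, let $X$ be $\Sing_n$ or $\Sing_n(\eta)$, and let $M_0$ be a compact piece of $M$. Then $\dim(X\times M_0)\le\dim X+k$. The fibre over $a$ of the map $(\xi,m)\mapsto\xi-m$ on $X\times M_0$ is bi-Lipschitz to $X\cap(M_0+a)$. Apply \eqref{E:eil} and Theorem \ref{T:known}, and cover $M$ by countably many pieces.
\end{proof}

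The next argument is a case of the principle that divergent trajectories in rational rank one are the obvious ones \cite{Da}.

\begin{proof}[Proof of Proposition \ref{P:line}]
Write $n=2e-1$. Let $K\subset\RR$ be a number field of degree $e$, with integral basis $\omega_1=1,\omega_2,\dots,\omega_e$. Consider the line
$$\xi(s)=(\omega_2,\dots,\omega_e,s\omega_1,\dots,s\omega_e).$$
The values of integer forms at $\xi(s)$ are the numbers $a+bs$ with $a,b$ integers of $K$.

Suppose that $s\notin K$ and $\xi(s)$ is singular. For $T=2^j$ large there is a pair $(a_j,b_j)\ne0$ with all conjugates $O(T)$ and $a_j+b_js=o(T^{-n})$. The algebraic integer $a_jb_{j+1}-a_{j+1}b_j$ is $o(T^{1-n})$, and its other conjugates are $O(T^2)$. Its norm is therefore $o(1)$, so it vanishes for large $j$.

Hence $(a_j,b_j)=c_j(a,b)$ for a fixed pair $(a,b)$. Here $c_j\ne0$ lies in a fixed fractional ideal and has conjugates $O(T)$, so $|c_j|\gg T^{1-e}$. Since $a+bs\ne0$, this contradicts $a_j+b_js=o(T^{-n})$.
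\end{proof}

\section{The estimate for surfaces}\label{S:surf}

In this section we prove Theorem \ref{T:main} for $k=2$. Let $U\subset\RR^2$ be an open disc, and let $f(s)=(s,\varphi(s))$, $s\in U$, parametrize a piece of $M$. We assume that $f$ and its first two derivatives are bounded. Put $d=n+1$. Unless stated otherwise, implied constants depend only on $f$ and $n$.

\subsection{Reformulation by successive minima and the strategy of proof}

We regard $P=(p_0,p)\in\RR^d$ as a \emph{form}, that is, as the function $P(s)=p_0+p\cdot f(s)$, and we write $|P|=|p|$. The first and second derivatives of $P$ are $O(|P|)$. For $s\in U$ and $0<\rho\le1$, define a norm on $\RR^d$ by
$$\|P\|_{s,\rho}=\max\{|P(s)|/\rho,\ |P|\}.$$
Let $\lambda_1(s,\rho)\le\dots\le\lambda_d(s,\rho)$ be the successive minima of $\ZZ^d$ for this norm, and put $\lambda=\lambda_d$. For $\rho'\le\rho$ we have
\begin{equation}\label{E:mono}
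\lambda_i(s,\rho)\le\lambda_i(s,\rho')\le\frac{\rho}{\rho'}\lambda_i(s,\rho).
\end{equation}
Also $\lambda_i(s',\rho)\asymp\lambda_i(s,\rho)$ when $|s-s'|\ll\rho$. Minkowski's second theorem and the standard basis give
\begin{equation}\label{E:mink}
\prod_{i=1}^d\lambda_i(s,\rho)\asymp\rho^{-1},\qquad \rho^{-1/d}\ll\lambda(s,\rho)\ll\rho^{-1}.
\end{equation}

\begin{lemma}\label{L:crit}
Let $0<\epsilon<1$. If $\lambda_1(s,x)\ll x^\epsilon\lambda(s,x)$ for all small $x>0$, then $\hat\omega(f(s))\ge n+d\epsilon$.
\end{lemma}

\begin{proof}
By \eqref{E:mink}, $\lambda_1(s,x)^d\ll x^{\epsilon-1}$. For large $T$, choose $x\asymp T^{-d/(1-\epsilon)}$ with $\lambda_1(s,x)\le T$. We obtain a nonzero integer form with $|P|\le T$ and $|P(s)|\le xT\ll T^{-n-d\epsilon}$. Since $|P(s)|<1$, we have $|P|>0$.
\end{proof}

Let $C_0=C_0(n)$ be the constant of Lemma \ref{L:bridge} below. Let $\kappa>0$ be small in terms of $n$, and let $H_0$ be an integer, large in terms of $f$ and $\kappa$. Set
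$$H_{j+1}=H_j^{1+\kappa},\qquad E_j=H_j^{\kappa^2},\qquad G_j=E_j^{C_0}.$$

\begin{definition}
A closed disc $B(s,\rho)\subset U$ with $\rho\le1$ is a \emph{$j$-disc} if there is an integer form $P$ such that
\begin{equation}\label{E:disc}
\begin{gathered}
P(s)=0,\qquad |P|\le G_jH_j,\qquad|\nabla P(s)|\ge H_j/G_j,\\
E_j|P|\le\lambda(s,\rho)\le G_j^7H_j .
\end{gathered}
\end{equation}
\end{definition}

Note that the index $j$ prescribes the size of $\lambda$ and not the radius.

\begin{lemma}\label{L:step}
Let $B(s,\rho)$ be a $j$-disc. Then $B(s,\rho/2)$ contains finitely many disjoint $(j+1)$-discs of a common radius $\rho'$, carrying weights of sum $1$, such that:
\begin{enumerate}
\item if $y$ lies in one of them and $\rho'\le x\le\rho$, then $\lambda_1(y,x)\ll E_j^{-1}\lambda(y,x)$;
\item each weight is at most $G_{j+1}^{15}\,\dfrac{H_j}{H_{j+1}}\,\dfrac{\rho'}{\rho}$;
\item those meeting a given disc of radius $x\in[\rho',\rho]$ have total weight at most $G_{j+1}^{15}\,x/\rho$.
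\end{enumerate}
\end{lemma}

This lemma is proved in \S\ref{SS:step}. We first show that it implies the theorem.

\begin{proof}[Proof of Theorem \ref{T:main}]
Take an integer form $P(s)=H_0s_1+p_0$ with a zero $s$ near the centre of $U$. By \eqref{E:mono} and \eqref{E:mink} there is $\rho\ll H_0^{-1}$ with $\lambda(s,\rho)=E_0H_0$. Then $B(s,\rho)$ is a $0$-disc. Iterating Lemma \ref{L:step} gives a Cantor set $\mathcal K$, and the weights define a probability measure $\mu$ on it.

Let $y\in\mathcal K$ lie in the discs $B_0\supset B_1\supset\cdots$, of radii $\rho_0>\rho_1>\cdots$. Let $\rho_{j+1}\le x\le\rho_j$. By \eqref{E:mink} and \eqref{E:disc},
\begin{equation}\label{E:xlow}
x\gg H_{j+1}^{-d(1+7C_0\kappa^2)}\ge H_{j+1}^{-2d}.
\end{equation}
Thus $E_j^{-1}\le H_{j+1}^{-\kappa^2/2}\ll x^{\kappa^2/(4d)}$. Property (1) and Lemma \ref{L:crit} give $\hat\omega(f(y))\ge n+\kappa^2/4$.

By (2), the quantity $H_j\mu(B_j)/\rho_j$ grows by a factor at most $G_{j+1}^{15}$ at each step. The disc $B(y,x/2)$ lies in $B_j$. So (3) gives, with a constant depending on $B_0$,
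$$\mu(B(y,x/2))\ll\frac x{H_j}\prod_{i\le j+1}G_i^{15}\le x\,H_{j+1}^{-1+\kappa+30C_0\kappa},$$
where we used $\prod_{i\le j+1}H_i\le H_{j+1}^{2/\kappa}$. By \eqref{E:xlow}, the right side is $O(x^{1+1/d-C_1\kappa})$ with $C_1=C_1(n)$. The mass distribution principle gives $\dim f(\mathcal K)\ge2-\frac n{n+1}-C_1\kappa$. Take $\kappa=2\sqrt\eta$.
\end{proof}

\subsection{The bridging lemma}

The following lemma starts a new excursion near any point of a curve. It makes no assumption on the first $d-1$ minima.

\begin{lemma}\label{L:bridge}
There is $C_0=C_0(n)\ge1$ with the following property. Let $E$ be large, $G=E^{C_0}$, $h\ge G^2$ and $\rho\le1$. Let $\gamma:[-\rho,\rho]\to U$ be a unit speed $C^2$ curve with $|\gamma''|\le h^{1/2}$ and $\lambda(\gamma(0),\rho)\le h$. Then there are a power of two $r\le\rho/E$, a number $t$ with $|t|\le\min\{Gr,\rho/E\}$, and an integer form $Q$ such that
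\begin{equation}\label{E:bridge}
\begin{gathered}
Q(\gamma(t))=0,\qquad|(Q\circ\gamma)'(t)|\ge2h/G,\\
\max\{h,E^2|Q|\}\le\lambda(\gamma(t),r)\le Gh .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Define $c_0=3$, $c_{a+1}=c_a+d(c_a+3)+1$ and $C_0=c_d$. Put
$$L_a=E^{c_a}h,\qquad\theta_a=E^{-d(c_a+3)},\qquad s=\gamma(0).$$

\medskip
\textsl{Step 1: Choice of a scale.}
For $0\le a\le d$, choose $\rho_a$ with $\lambda(s,\rho_a)=L_a$. These scales decrease, and they satisfy $\rho_a\le\rho/E^3$ and $\rho_a\ll1/h$. Let $W_a$ be the real span of the integer forms $S$ with $\|S\|_{s,\rho_a}\le h$. Then $\RR^d\ne W_0\supset\dots\supset W_d$, so $W_a=W_{a+1}$ for some $a<d$.

Fix such an $a$, and write $W=W_a$, $L=L_a$, $\theta=\theta_a$, $\sigma=\rho_a$. Then
$$L_{a+1}=EL/\theta\le Gh,\qquad\theta^{-1/d}h=E^3L.$$
For any form $S$ we have $|(S\circ\gamma)''|\ll h^{1/2}|S|$, and $h^{1/2}\sigma\ll1/G\le\theta/E$. Hence
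\begin{equation}\label{E:taylor}
|(S\circ\gamma)'(t)-(S\circ\gamma)'(0)|\le\theta|S|\qquad(|t|\le\sigma).
\end{equation}

\medskip
\textsl{Step 2: All of $W$ nearly vanishes at $s$.}
We claim that
\begin{equation}\label{E:W}
|w(s)|\le\theta\sigma|w|\qquad\text{for all }w\in W.
\end{equation}
Suppose that $w\in W$ violates this. Let $V$ be an integer form with $\|V\|_{s,\sigma}\le L$. The real form $V'=V-\frac{V(s)}{w(s)}w$ vanishes at $s$ and has $|V'|\le2L/\theta$.

The space $W=W_{a+1}$ has a basis of integer forms of $\|\cdot\|_{s,\rho_{a+1}}$-norm at most $h$. Rounding coefficients in this basis, we find an integer form in $V+W$ of norm at most $2L/\theta+dh$. As $V$ varies, these forms and the basis of $W$ span $\RR^d$. Hence $L_{a+1}\le2L/\theta+dh$, which is false for large $E$.

Let $m=\dim W<d$, and let $S_1,\dots,S_m\in W$ be independent integer forms realizing the first $m$ minima at $(s,\sigma)$. By \eqref{E:W}, $|S_i|=\lambda_i(s,\sigma)\le h$. The remaining minima exceed $h$.

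\medskip
\textsl{Step 3: The case where $|(S_i\circ\gamma)'(0)|\ge4\theta|S_i|$ for some $i$.}
Let $Q$ be an integer multiple of $S_i$ with $h/2\le|Q|\le h$. By \eqref{E:taylor}, $|(Q\circ\gamma)'|\ge2\theta|Q|\ge2h/G$ on $[-\sigma,\sigma]$. By \eqref{E:W}, $Q\circ\gamma$ therefore has a zero $t$ in this interval. Take a power of two $r\in(\sigma/2,\sigma]$. Then $\lambda(\gamma(t),r)\asymp L\ge E^3h$, and \eqref{E:bridge} follows.

\medskip
\textsl{Step 4: The remaining case.}
The function $Q_0(y)=\gamma'(0)\cdot(y-s)$ is a real form with $|Q_0|=1$. Since $\lambda(s,\sigma)=L$, for any constant $A$ there is an integer form $Q$ with $\|Q-ALQ_0\|_{s,\sigma}\le dL$. Take $A$ large in terms of $f$. Then
$$|Q|\ll L,\qquad|Q(s)|\le dL\sigma,\qquad(Q\circ\gamma)'\ge2dL\ \text{ on }[-\sigma,\sigma].$$
So $Q(z)=0$ for some $z=\gamma(t)$ with $|t|\le\sigma$. Take a power of two $r\in(\theta\sigma/2,\theta\sigma]$. Then $|t|\le Gr$.

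By \eqref{E:taylor}, \eqref{E:W} and the case assumption, $|S_i(z)|\ll r|S_i|$. Hence $\lambda_i(z,r)\ll\lambda_i(s,\sigma)$ for $i\le m$, and \eqref{E:mink} gives
$$\lambda(z,r)^{d-m}\ge\prod_{i>m}\lambda_i(z,r)\gg\theta^{-1}\prod_{i>m}\lambda_i(s,\sigma)\ge\theta^{-1}h^{d-m}.$$
Thus $\lambda(z,r)\gg E^3L$. Also $\lambda(z,r)\ll L/\theta\le Gh/E$ by \eqref{E:mono}. This proves \eqref{E:bridge}.
\end{proof}

\subsection{Proof of Lemma \ref{L:step}}\label{SS:step}

Write $H=H_j$, $h=H_{j+1}$, $E=E_{j+1}$ and $G=G_{j+1}$. As $\kappa$ is small, $H\ge G^4$ and $h/H\ge G^8$. Let $P$ be as in \eqref{E:disc}.

\subsubsection{Common zeros on the curve $P=0$}
By \eqref{E:mink} and \eqref{E:disc}, $\rho\ll G/H$. So $\nabla P$ varies by $O(G^2)$ on $B(s,\rho)$, and $|\nabla P|\gg H/G$ there. The zero set of $P$ thus contains a unit speed curve $\gamma:[-\rho,\rho]\to B(s,\rho)$ with $\gamma(0)=s$ and $|\gamma''|\ll G^2$. Its tangent turns by $O(1/G)$ in total.

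For each $|t_0|\le\rho/4$ we have $\lambda(\gamma(t_0),\rho/2)\ll G^7H$, so $\lambda(\gamma(t_0),\rho/2)\le h$. Apply Lemma \ref{L:bridge} to the piece of $\gamma$ centred at $t_0$, with $\rho/2$ in place of $\rho$. We get $r$, $Q$ and a parameter $t$ with $|t-t_0|\le Gr$ satisfying \eqref{E:bridge}.

By \eqref{E:mink}, $(Gh)^{-d}\ll r\ll1/h$, so $r$ takes $O(\log h)$ values. Fix a value taken on a set of $t_0$ of outer measure at least $\rho/G$. Among the corresponding parameters $t$, choose a maximal $8r$-separated set. This gives
\begin{equation}\label{E:N}
N\gg\rho/(G^2r)
\end{equation}
points $z=\gamma(t)$. The discs $B(z,r)$ are disjoint and lie in $B(s,\rho/2)$. Put $\rho'=rH/h$.

\subsubsection{The pencil through a common zero}
Fix one of these points $z$, with its form $Q$. Let $e=\gamma'(t)$ and $e^\perp=\nabla P(z)/|\nabla P(z)|$, and write $\nabla Q(z)=\beta e+\beta'e^\perp$. Then $|\beta|\ge2h/G$ and $|\beta'/\beta|\ll G^2$. Let $D$ be the disc of radius $rG^{-6}$ centred at
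$$z+rG^{-3}\big(e^\perp-(\beta'/\beta)e\big).$$
It lies in $B(z,r/2)$. Since $r\ll G^{-8}$, Taylor's formula gives, for $y\in D$,
\begin{equation}\label{E:PQ}
rG^{-4}H\ll P(y)\ll rG^{-2}H,\qquad|Q(y)|\ll rG^{-6}|Q|.
\end{equation}
So $g=Q/P$ satisfies $|g(y)|\,|P|\ll|Q|/G$ on $D$. As $\partial_eP(z)=0$,
\begin{equation}\label{E:num}
|\partial_eQ(y)-g(y)\partial_eP(y)|=|\beta|+O(r|Q|)\ge h/G .
\end{equation}
Dividing by $P(y)$, we get $|\partial_eg|\gg G/\rho'$ on $D$. Hence $g$ takes an integer value on every segment in $D$ of length $\rho'$ parallel to $e$.

Take a maximal $8\rho'$-separated set in the concentric disc of half the radius of $D$. Move each of its points by at most $\rho'$ to a point $y$ where $b=g(y)$ is an integer. We obtain $\asymp G^{-12}(r/\rho')^2$ disjoint discs $B(y,\rho')\subset B(z,r)$.

We check that $B(y,\rho')$ is a $(j+1)$-disc, with the form $P'=Q-bP$. We have $P'(y)=0$ and $|P'|\le2|Q|\le Gh$, and $|\nabla P'(y)|\ge h/G$ by \eqref{E:num}. Moreover
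\begin{equation}\label{E:gap}
\lambda(y,\rho')\ge\lambda(y,r)\gg\lambda(z,r)\gg E^2|P'|.
\end{equation}
For the upper bound, take $d$ independent integer forms $V$ with $\|V\|_{y,r}\ll Gh$. From each subtract $mP$, where $m$ is the integer nearest to $V(y)/P(y)$. By \eqref{E:PQ}, $|m|\ll G^5h/H$. So the new forms have $|\cdot|\ll G^6h$, and their values at $y$ are $O(\rho'h)$. Together with $P$ they span $\RR^d$. Hence $\lambda(y,\rho')\ll G^6h$, as required.

\subsubsection{Verification of {\rm(1)--(3)}}
Let $y^*\in B(y,\rho')$. For $r\le x\le\rho$ we have $\|P\|_{y^*,x}\ll|P|$, while $\lambda(y^*,x)\gg\lambda(s,\rho)\ge E_j|P|$. For $\rho'\le x\le r$ we have $\|P'\|_{y^*,x}\ll|P'|$, while $\lambda(y^*,x)\gg E^2|P'|$ as in \eqref{E:gap}. This proves (1).

Divide the weight equally among the points $z$, and then equally among the discs attached to each $z$. By \eqref{E:N}, each weight is
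$$\ll G^{14}\,\frac r\rho\Big(\frac{\rho'}r\Big)^2=G^{14}\,\frac Hh\,\frac{\rho'}\rho .$$
This proves (2).

A disc of radius $x\ge r$ meets $O(x/r)$ of the discs $B(z,r)$, and these carry total weight $O(G^2x/\rho)$. A disc of radius $x\in[\rho',r]$ meets $O((x/\rho')^2)$ of the new discs, of total weight $\ll G^{14}x^2/(r\rho)\le G^{14}x/\rho$. This proves (3). \qed

\section{The estimate for plane curves}\label{S:curve}

In this section we prove Theorem \ref{T:curve}. Passing to a short compact subarc, we may assume that $\Gamma$ is a segment or has nowhere vanishing curvature. We may also assume that $\Gamma$ lies in no rational line, since otherwise there is nothing to prove. The construction takes place near the midpoint of $\Gamma$. Unless stated otherwise, implied constants depend only on $\Gamma$.

\subsection{Reformulation by rational points and the strategy of proof}

Forms are now affine functions $P(y)=p_0+p\cdot y$ on $\RR^2$. We write $|P|=|p|$ and denote the zero line by $Z(P)$. A rational point $x$ with denominator $q$ corresponds to the primitive vector $\bx=(q,qx)\in\ZZ^3$. Two planar lattices will be used.

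First, the linear parts of the integer forms vanishing at $x$ make up a lattice $\Lambda_x$ of covolume $q$. Let $\nu(x)$ be its second minimum. Then $q\ll\nu(x)^2$, and for every primitive $P$ vanishing at $x$,
\begin{equation}\label{E:nu}
\nu(x)\ll\max\{|P|,\ q/|P|\}.
\end{equation}

Second, let $P$ be primitive and let $u$ be a Euclidean coordinate along $Z(P)$. The linear map $\bx\mapsto(q,qu(x))$ sends the integer vectors orthogonal to $P$ onto a lattice $\Lambda_P$ of covolume $|P|$. In particular, distinct rational points $x_1,x_2\in Z(P)$ satisfy
\begin{equation}\label{E:sep}
q_1q_2|x_1-x_2|\ge|P|,
\end{equation}
with equality if $\bx_1\wedge\bx_2$ is primitive. Nonzero vectors of $\Lambda_P$ with $q=0$ have length at least $1$.

\begin{lemma}\label{L:prim}
Fix a rectangle in $\RR^2$. A lattice of covolume $\Delta$ with sufficiently small second minimum has $\asymp1/\Delta$ primitive points in it.
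\end{lemma}

\begin{proof}
Let $b_1,b_2$ be a reduced basis. Count the lattice points in the rectangle that are divisible by $m$ and lie off $\RR b_1$. There are none unless $m\ll1/|b_2|$, and in that range there are $\mathrm{area}/(m^2\Delta)+O(1/(m|b_1|))$. M\"obius inversion gives the claim, because $|b_1|^{-1}\log(1/|b_2|)=o(1/\Delta)$.
\end{proof}

Both lines and points give cusp excursions. For an integer form $P$ with $|P|>0$ and a rational point $x$,
\begin{align}
T^2\psi_y(T)&\le T^2|P(y)|&&\text{for }T\ge|P|,\label{E:covline}\\
T^2\psi_y(T)&\ll Tq|y-x|&&\text{for }T\ge2\sqrt q.\label{E:covpoint}
\end{align}
The second bound is Minkowski's theorem for $\Lambda_x$ and a rectangle with side $4q/T$ parallel to $y-x$ and other side $T$.

Fix $\kappa>0$ smaller than an absolute constant, and $E_0$ large in terms of $\kappa$ and $\Gamma$. Let $\lambda_*\ge1$ be a parameter. For a rational point $x\notin\Gamma$ with denominator $q$, set
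\begin{gather*}
\delta=\operatorname{dist}(x,\Gamma),\qquad\lambda=\frac1{q\delta},\qquad E=(\lambda/\lambda_*)^{\kappa^2},\qquad R=E^{1/\kappa},\\
h=\lambda/E^3,\qquad\rho=h^{-3},\qquad N=\frac{h^2}{qE^2},\qquad I(x)=\Gamma\cap B(x,2E^2\delta).
\end{gather*}
The same quantities for a point $x^+$ carry a superscript $+$. Since $\kappa$ is small, each fixed power of $E$ that occurs below is negligible against $R$, and each fixed power of $R$ is negligible against $\lambda$.

\begin{definition}
The point $x$ is an \emph{anchor} if $E\ge E_0$ and $\nu(x)\le\lambda/E^6$. A point $y$ is \emph{covered} on an interval if $T^2\psi_y(T)\ll\lambda_*T^{-\kappa^2/2}$ for all $T$ in that interval.
\end{definition}

For $T\le\lambda^2$, the bound $T^2\psi_y(T)\ll1/E$ suffices for this. An anchor has $q\ll h^2E^{-6}$, so $N\gg E^4$. By \eqref{E:covpoint}, every $y\in I(x)$ is covered on $[2\sqrt q,h]$.

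\begin{lemma}\label{L:start}
For some $\lambda_*\ge1$ there is an anchor near the midpoint of $\Gamma$.
\end{lemma}

\begin{lemma}\label{L:succ}
Let $x$ be an anchor. Then $I(x)$ contains $\gg N$ disjoint arcs $J$ of length $\rho$, called \emph{cells}. To each cell is attached a finite set $X_J$ of anchors $x^+$, whose arcs $I(x^+)$ are disjoint and lie in the middle half of $J$. For each $x^+\in X_J$:
\begin{enumerate}
\item $\lambda^+\ge\lambda\sqrt R$, and every $y\in I(x^+)$ is covered on $[h,2\sqrt{q^+}]$;
\item $N^+\,\#X_J\ge(E^+)^{-80}\lambda^+/\lambda$;
\item an arc of length $r\in[\rho^+,\rho]$ meets at most $R^{32}(r/\rho)^{1/3}\,\#X_J$ of the arcs attached to $J$.
\end{enumerate}
\end{lemma}

These lemmas are proved in the next two subsections.

\begin{proof}[Proof of Theorem \ref{T:curve}]
Iterate Lemma \ref{L:succ}, starting from the anchor of Lemma \ref{L:start}. Divide mass equally among the cells of each anchor and among the anchors of each cell. This gives a probability measure $\mu$ on a Cantor set. Each point $y$ of this set is covered on a half-line, so $\hat\omega(y)\ge2+\kappa^2/2$.

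Let $y$ lie in a cell $J$ of an anchor $x$. By (1), $E^+\ge E^{1+\kappa/2}$. So the product of the parameters $E$ of $x$ and its ancestors is $R^{O(1)}$, with an absolute exponent. Then (2) gives $\mu(J)\ll R^{O(1)}/\lambda$, with a constant depending on the first anchor.

Let $x^+$ be the next anchor of $y$, and let $\rho^+\le r\le\rho$. The arc of length $r/2$ centred at $y$ lies in $J$. By (3), its measure is
$$\ll R^{O(1)}\lambda^{-1}hr^{1/3}\le r^{1/3-O(\kappa)},$$
since $R\le\lambda^\kappa\le r^{-\kappa}$. Apply the mass distribution principle with $\kappa=\sqrt{2\eta}$.
\end{proof}

\subsection{Proof of Lemma \ref{L:start}}
The arc $\Gamma$ contains $O(D)$ rational points of denominator at most $D$. Indeed, a segment contains at most one. If $\Gamma$ is curved, three such points in an arc of length $r$ span a triangle whose area is $O(r^3)$ and at least $D^{-3}/2$.

A rational point of denominator $q$ is a zero of $O(1+H^2/q)$ primitive forms with $|P|\le H$. So $O(H^2\log H)$ such forms vanish at a rational point of $\Gamma$ with denominator at most $H^2$.

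Fix a small $\theta>0$. There are $\gg_\theta H^3$ primitive forms with $H/2\le|P|\le H$ whose line crosses $\Gamma$ near the midpoint, at an angle in $[\theta,2\theta]$. For large $H$, choose one whose crossing point $\alpha$ is not rational of denominator at most $H^2$.

Minkowski's theorem in $\Lambda_P$ gives a rational $x\in Z(P)$ with $q\le H^2$ and $q|x-\alpha|\le1/H$. Necessarily $x\ne\alpha$. Then $\delta\asymp\theta|x-\alpha|$, so $\lambda\gg H/\theta$, while $\nu(x)\ll H$ by \eqref{E:nu}. If $\theta$ is small and $H$ is large, $x$ is an anchor for $\lambda_*=\lambda E_0^{-1/\kappa^2}$. \qed

\subsection{Proof of Lemma \ref{L:succ}}

\subsubsection{A fan of nearly tangent lines}
Use orthonormal coordinates, tangent and normal to $\Gamma$ at its point nearest to $x$. Apply Lemma \ref{L:prim} to $\Lambda_x$ rescaled by $(E^2/h,1/h)$; its second minimum is at most $1/E$. We get $\asymp N$ primitive forms $P$ vanishing at $x$ whose linear parts satisfy
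$$h/(2E^2)\le p_1\le h/E^2,\qquad h/4\le p_2\le h/2 .$$
Thus $h/4\le|P|\le h$, and the slopes of the lines $Z(P)$ differ by $\gg q/h^2$.

Within distance $O(E^2\delta)$ of $x$, the arc $\Gamma$ deviates from its tangent by $O(E^4\delta^2)$, which is negligible against $\delta$. So $Z(P)$ crosses $\Gamma$ at an angle $\asymp E^{-2}$, at a point $\alpha_P$ with $E^2\delta/5\le|\alpha_P-x|\le3E^2\delta/2$. These points are $\gg E^4\delta q/h^2=E\rho$ apart, and they lie in an arc of length $\ll E^2\delta=NE\rho$. Let $J_P\subset I(x)$ be the arc of length $\rho$ centred at $\alpha_P$. The cells will be chosen among the $J_P$.

Put $A=E^{13}$ and $D_0=Rh^2$. For a rational point $x_0\in Z(P)$, write $\ell_0=|x_0-\alpha_P|$. Call $x_0$ \emph{close} if
$$q_0\le A^2D_0\quad\text{and}\quad q_0\ell_0\le|P|/D_0 ,$$
and \emph{deep} if in addition $q_0^2\ell_0\le|P|/A$.

Since $q|x-\alpha_P|\asymp1/(Eh)$, the point $x$ is not close. So for a close point, \eqref{E:sep} gives $h\ll qq_0|x-x_0|\ll q/(Rh)+q_0/(Eh)$. Hence
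\begin{equation}\label{E:close}
q_0\gg Eh^2,\qquad\ell_0\ll\rho/R .
\end{equation}

Call $P$ \emph{blocked} if it has a deep point with $\ell_0<\rho R^{-30}$. If at least half of the forms are unblocked, we use their arcs $J_P$ as cells, by \S\ref{SSS:deep} and \S\ref{SSS:none}. Otherwise we use \S\ref{SSS:blocked}. In the first two cases we will have $\lambda^+\le\lambda R^{31}$. This implies $E^+\le E^2$ and makes (3) trivial.

\subsubsection{Unblocked lines with a deep point}\label{SSS:deep}
Let $X_{J_P}$ consist of one deep point $x^+=x_0$. Then $\delta^+\asymp\ell_0/E^2$ and $\lambda^+\asymp E^2/(q_0\ell_0)$. By closeness, \eqref{E:close} and $\ell_0\ge\rho R^{-30}$, we have $\lambda R/E\ll\lambda^+\ll\lambda R^{30}$. By \eqref{E:nu},
$$\nu(x^+)\ll q_0/h\ll1/(Aq_0\ell_0)\ll\lambda^+/A,$$
so $x^+$ is an anchor.

Each $y\in I(x^+)$ is within $O(E^2\ell_0)$ of $\alpha_P$. So it lies in the middle half of $J_P$, and $|P(y)|\ll h\ell_0$. For $h\le T\le2\sqrt{q_0}$, \eqref{E:covline} gives $T^2\psi_y(T)\ll hq_0\ell_0\ll1/R$. This proves (1).

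Finally, $N^+=(E^+)^{-8}(\lambda^+)^2/q_0$ and $\lambda^+/q_0\gg1/(q_0^2\ell_0)\ge1/\lambda$. This proves (2).

\subsubsection{Lines without a deep point}\label{SSS:none}
By Minkowski's theorem in $\Lambda_P$, there is a close point $x'$ with $q'\le D_0$. Put $\ell=|x'-\alpha_P|$. Since $x'$ is not deep,
\begin{equation}\label{E:xp}
\frac{|P|}{AD_0}\le q'\ell\le\frac{|P|}{D_0},\qquad\frac{|P|}{AD_0^2}\le\ell\le\frac{A|P|}{D_0^2}.
\end{equation}

Choose Euclidean coordinates $(u,v)$ with origin $\alpha_P$, and the sign of $P$, so that $x'=(\ell,0)$, $P=|P|v$, and $\Gamma$ is given by $v=\tau u+O(u^2)$ with $0<\tau\asymp E^{-2}$. Write $e=qu$.

The rectangle $|q|\le A^2D_0$, $|e|\le|P|/(A^3D_0)$ contains no nonzero point of $\Lambda_P$, since a primitive one would be deep. By Minkowski's second theorem, its dilate by $O(A)$ contains two independent points. So for a large absolute constant $C_2$, every axis-parallel rectangle with sides
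$$C_2A^3D_0\quad\text{and}\quad w=C_2|P|/(A^2D_0)$$
meets every translate of $\Lambda_P$.

The integer vectors with $P\cdot\bx^+=1$ are primitive, and their coordinates $(q^+,e^+)$ form such a translate. Put $e_0=1/(\tau|P|)$. Choose such vectors with
$$e_0+w\le e^+\le e_0+2w,\qquad e_0/\ell\le q^+\le(1+\tau)e_0/\ell,$$
and with denominators at least $C_2A^3D_0$ apart. The range for $q^+$ has length $1/(|P|\ell)\gg RD_0/A$, so we can take $\gg R/A^4$ of them. Let $X_{J_P}$ be the set of corresponding rational points.

Such a point $x^+$ has coordinates $u^+=\ell(1+O(\tau))$ and $v^+=\tau e_0/q^+\asymp\tau\ell$. Moreover
$$\tau u^+-v^+\asymp\tau w/q^+\asymp\tau^2\ell/(A^2R),$$
and by \eqref{E:close} the term $O(\ell^2)$ is negligible against this. Therefore
$$\delta^+\asymp\tau w/q^+,\qquad\lambda^+\asymp A^2Rh/\tau\asymp A^2R\lambda/E .$$

The vector $\bx'\wedge\bx^+$ is primitive, because $P\cdot\bx'=0$ and $P\cdot\bx^+=1$. Its linear part has length $q'q^+|x'-x^+|\asymp q'/h$. By \eqref{E:nu} and \eqref{E:xp},
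$$\nu(x^+)\ll\max\{Rh,\ 1/(\tau q'\ell)\}\ll ARh/\tau\ll\lambda^+/A .$$
So $x^+$ is an anchor. Property (2) follows from $\#X_{J_P}\gg R/A^4$ and $N^+\ge1$.

By \eqref{E:xp}, the coordinates $u^+=e^+/q^+$ of different points differ by $\gg A^4w/q^+$. The arcs $I(x^+)$ have diameter $O(E^4\delta^+)$, so they are disjoint. Each $y\in I(x^+)$ has $|y-x'|\ll\tau\ell$ and $|P(y)|\ll h\tau\ell$, and lies in the middle half of $J_P$.

For $h\le T\le2\sqrt{q'}$, \eqref{E:covline} gives $T^2\psi_y(T)\ll1/R$. The point $x'$ bridges the remaining range. Indeed, $q^+\asymp1/(\tau h\ell)$, so for $2\sqrt{q'}\le T\le2\sqrt{q^+}$, \eqref{E:covpoint} gives
$$T^2\psi_y(T)\ll\sqrt{q^+}\,q'\tau\ell\ll(\tau q'^2\ell/h)^{1/2}\ll1/E .$$
It is here that the small angle is essential. This proves (1).

\subsubsection{Blocked lines}\label{SSS:blocked}
Suppose that at least half of the forms are blocked. Then $\gg N$ blocked forms $P$ have a blocked neighbour $\widetilde P$ with $|\alpha_P-\alpha_{\widetilde P}|\asymp E\rho$. We use their arcs $J_P$ as cells.

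Fix such a pair, with blocking deep points $x_1,x_2$. Let $S$ be a primitive form vanishing at both, and put $H=|S|$. The line $Z(S)$ is within $O(\rho R^{-30})$ of every point of $J_P$. It makes an angle $O(R^{-30})$ with $\Gamma$ at $\alpha_P$. We claim that
\begin{equation}\label{E:H}
\lambda\ll H\le R^3h .
\end{equation}
The upper bound follows from \eqref{E:sep}, which gives $H\ll A^4D_0^2E\rho$. For the lower bound, note that $x\notin Z(S)$, since otherwise $Z(P)=Z(S)=Z(\widetilde P)$. The estimates just made, together with $|x-\alpha_P|\ll E^2\delta$, show that $\operatorname{dist}(x,Z(S))\ll\delta$. Hence $1/q\le|S(x)|\ll H\delta$.

Consider the signed distance to $Z(S)$ along the arc of length $\rho R^{-7}$ centred at $\alpha_P$. This function is not identically zero. Its second derivative either vanishes identically or has absolute value $\asymp1$. Keeping away from the endpoints, and from the at most three zeros of the function and its derivative, we find a subarc $J'$ of length $\asymp\rho R^{-7}$ on which the distance is $\asymp\delta_1$. Here $0<\delta_1\ll\rho R^{-30}$. Put
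$$Y=(H\delta_1)^{-1/2},\qquad F=(Y/\lambda_*)^{\kappa^2},\qquad D=\frac{HY}{F^4},\qquad\sigma=\frac H{D^2}=\delta_1F^8 .$$
By \eqref{E:H}, $Y\ge\lambda R^{13}$. Since $F=E(Y/\lambda)^{\kappa^2}$, it follows that
\begin{equation}\label{E:Y}
Y/F^{12}\ge\lambda R^{12},\qquad D\gg h^2R^{12}.
\end{equation}

Measure $u$ along $Z(S)$ from the point nearest to the midpoint of $J'$. Rescale $\Lambda_S$ by $(1/D,1/(D|J'|))$. The vectors coming from $x_1,x_2$ then have length $O(A^2ER^{-4})$, so Lemma \ref{L:prim} applies. It gives $\asymp|J'|/\sigma$ rational points $x^+\in Z(S)$ with $D/2\le q^+\le D$ and $|u(x^+)|\le|J'|/5$. Let $X_{J_P}$ be the set of these points. By \eqref{E:sep}, they are $\sigma$-separated.

They have $\delta^+\asymp\delta_1$, so $\lambda^+\asymp YF^4$ and $E^+\asymp F^{1+4\kappa^2}$. By \eqref{E:nu}, \eqref{E:H} and \eqref{E:Y},
$$\nu(x^+)\ll Y/F^4\asymp\lambda^+/F^8.$$
So they are anchors. The arcs $I(x^+)$ have diameter $O(F^3\delta_1)$, so they are disjoint and lie in $J'$.

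Let $y\in J'$. For $h\le T\le R^3h$, the form $P$ gives
$$T^2\psi_y(T)\ll R^6h^3\rho R^{-7}=1/R.$$
For $H\le T\le2\sqrt D$ we have $T\ll Y/F^4$, and the form $S$ gives
$$T^2\psi_y(T)\ll T^2/Y^2\ll F^{-8}\ll\lambda_*T^{-\kappa^2/2}.$$
This proves (1).

Finally, by \eqref{E:H} and \eqref{E:Y},
$$\#X_{J_P}\asymp\frac{HY^2}{h^3R^7F^8}\gg\frac{R^5\lambda^+}h .$$
This proves (2), and it shows that $\#X_{J_P}\ge(\rho/\rho^+)^{1/3}$. An arc of length $r\in[\rho^+,\rho]$ meets $O(1+r/\sigma)$ of the arcs $I(x^+)$. Their proportion is
$$\ll(\rho^+/\rho)^{1/3}+R^7r/\rho\ll R^7(r/\rho)^{1/3}.$$
This proves (3). \qed

\end{document}
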